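\documentclass{siamltex}
\usepackage{amsmath,amssymb,bm}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bu}{\bm{u}}
\newcommand{\bv}{\bm{v}}
\newcommand{\bw}{\bm{w}}
\newcommand{\bz}{\bm{z}}
\newcommand{\be}{\bm{e}}
\newcommand{\bn}{\bm{n}}
\newcommand{\bU}{\bm{U}}
\newcommand{\bV}{\bm{V}}
\newcommand{\bS}{\bm{S}}
\newcommand{\bphi}{\bm{\varphi}}
\newcommand{\uE}{\bm{u}_E}
\newcommand{\step}[1]{\par\smallskip\noindent$\boxed{#1}$\ }
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The inviscid limit at a sharp edge:\\ Kutta condition and non-vanishing drag}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
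We show that the inviscid limit of the unforced Navier--Stokes equations fails in domains with a sharp edge, such as the exterior of a plate or of a cusped wing whose faces have bounded curvature. In two and three dimensions, consider any Leray--Hopf solution starting from a potential flow that is singular at the edge. Its mean squared $L^2$ distance from that flow over $[0,T]$, $T\le1$, and the mean work done against drag are bounded above and below by multiples of $T^{2/3}$, uniformly for small viscosity. Thus d'Alembert's paradox does not persist in the limit. We also derive the Kutta condition for strong inviscid limits. In a bounded simply connected planar domain with a sharp edge, and for generic smooth compactly supported data, no sequence of viscous solutions converges, even weakly, to an Euler solution with bounded vorticity. This remains true with Navier slip. The main tool is a $W^2_\infty$ diffeomorphism that flattens both faces of the edge at once. Its Piola transform yields Lipschitz solenoidal test fields that slide along the wall and detect the suction force at the edge.
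\end{abstract}

\section{Introduction}
We call a domain $\Omega\subset\R^d$, $d=2,3$, \emph{sharp-edged} if its boundary is compact and is smooth away from an edge $\gamma$, along which two faces meet tangentially and the fluid fills an angle $2\pi$; see Definition~\ref{d:domain}. Examples are the exterior of a flat or curved plate, the exterior of an airfoil with a cusped trailing edge, and a Jordan domain with an inward cusp. We study the limit $\nu\to0$ in
\begin{subequations}\label{NS}
\begin{gather}
\partial_t\bu+\bu\cdot\nabla\bu-\nu\Delta\bu+\nabla p=0,\quad \dv\bu=0\quad\text{in }\Omega,\qquad \bu(0)=\bu_0,\\
\bu=0\quad\text{on }\partial\Omega,\qquad \bu\to\bU\quad\text{as }|x|\to\infty .
\end{gather}
\end{subequations}
The stream $\bU$ is constant, and we put $\bU=0$ if $\Omega$ is bounded. The \emph{inviscid limit problem} asks whether $\bu$ converges in the energy norm to the Euler flow with the same data. For a body set impulsively in motion, that flow is the steady potential flow, which exerts no drag. The problem thus includes the question whether d'Alembert's paradox is valid in the limit of vanishing viscosity.

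For smooth boundaries, Kato \cite{Kato} proved that convergence is equivalent to the vanishing of the dissipation in a layer of width $\nu$. Convergence holds for a short time for analytic data \cite{SC} and for initial vorticity supported away from the wall \cite{Ma}; see the survey \cite{MM}. Instability results such as \cite{GN} use perturbations that depend on $\nu$, and they do not contradict convergence in $L^2$. Closest to our estimates are those of Vasseur--Yang \cite{VY}, who bound the possible discrepancy between the two flows from \emph{above}. Quan--Eyink \cite{QE} relate drag to dissipation for limits of flows past a smooth body, without deciding whether these quantities vanish. We know of no earlier \emph{lower} bound that is uniform in $\nu$, either for the distance to the potential flow past a fixed body or for the drag.

Both equations can be solved in the domains considered here. Lacave \cite{La1,La2} constructed ideal and viscous flows around an arc, and G\'erard-Varet--Lacave \cite{GL} obtained Euler flows with bounded vorticity in very general planar domains. The ideal velocity typically grows like $\dist(x,\gamma)^{-1/2}$. Aerodynamics discards this singularity by means of the \emph{Kutta condition}, whose viscous justification rests on formal asymptotics \cite{BS,Cr}. It predicts a starting vortex of size $t^{2/3}$ \cite{Kad,Pu}. We derive both the condition and the exponent from \eqref{NS}.

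The mechanism is the following. An inverse square root singularity pulls on the edge with a finite force \emph{tangent} to the wall. This is the classical edge suction \cite{Sa}, the counterpart of the $J$-integral of fracture mechanics \cite{Ri}. A viscous fluid can transmit a tangential force to the wall only by friction. We show that, when the dissipation is bounded, the friction within distance $\ell$ of the edge tends to zero with $\ell$, uniformly for small $\nu$. The singularity is therefore unattainable.

To state the results we need the variational form of \eqref{NS}. Let $\cD$ be the space of solenoidal fields in $C_c^\infty(\Omega)^d$, and let $\cH$ and $\cV$ be its closures in $L^2$ and $H^1$. We write $\|\cdot\|$ for the norm of $L^2(\Omega)$. Fix a solenoidal $\bU_0\in C_c^\infty(\R^d)^d$ that equals $\bU$ near $K:=\R^d\setminus\Omega$, with $\bU_0=0$ if $\bU=0$. Set
\[
\cR_t(\bphi):=\int_0^t\!\!\int_\Omega(\bu\otimes\bu-\nu\nabla\bu):\nabla\bphi-\int_\Omega(\bu(t)-\bu_0)\cdot\bphi ,
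\]
\[
W(t):=\cR_t(\bU_0),\qquad D(t):=\nu\int_0^t\|\nabla\bu\|^2 .
\]
Given $\bu_0\in\bU-\bU_0+\cH$, a \emph{Leray--Hopf solution} is a field $\bu$ such that $\bu-\bU+\bU_0$ belongs to $C_w([0,\infty);\cH)\cap L^2_{\rm loc}([0,\infty);\cV)$ and, for every $t\ge0$,
\begin{equation}\label{LH}
\cR_t(\bphi)=0\quad\forall\bphi\in\cD,\qquad
\tfrac12\|\bu(t)-\bU\|^2+D(t)\le\tfrac12\|\bu_0-\bU\|^2+W(t).
\end{equation}
The usual Galerkin method produces such solutions and needs no regularity of $\partial\Omega$. By \eqref{LH}, $W(t)$ does not depend on the choice of $\bU_0$. It is the weak form of $\int_0^t\bm F\cdot\bU$, where $\bm F$ is the force on the body, so it is the \emph{work done against drag}.

The \emph{potential flow} is $\uE:=\bU-\bU_0+\mathbb P\bU_0$, where $\mathbb P$ is the orthogonal projection onto $\cH$. Since $\uE-\bU\perp\cH$, the energy inequality for $\bu_0=\uE$ becomes
\begin{equation}\label{energy}
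\tfrac12\|\bu(t)-\uE\|^2+D(t)\le W(t).
\end{equation}

\begin{theorem}[non-vanishing drag]\label{T:drag}
Let $\Omega$ be an exterior sharp-edged domain, and suppose that $\uE$ is unbounded. There are a ball $B$ and constants $c,C>0$, depending only on $\Omega$ and $\bU$, with the following property. If $T>0$ and $0<\nu\le c\min\{T^{2/3},1\}$, then every Leray--Hopf solution with $\bu_0=\uE$ satisfies
\begin{equation}\label{lower}
c\min\{T^{2/3},1\}\le\frac1{2T}\int_0^T\|\bu-\uE\|_{L^2(\Omega\cap B)}^2\,dt\le\frac1T\int_0^TW\,dt .
\end{equation}
If $T\le1$, it also satisfies
\begin{equation}\label{upper}
W(t)\le C\,T^{2/3},\qquad 0\le t\le T.
\end{equation}
\end{theorem}

The hypothesis on $\uE$ holds for every flat plate that is not parallel to $\bU$. In the plane it holds for every connected body, unless $\bU$ lies on one exceptional line; see Lemma~\ref{l:unbounded}.

The next result concerns arbitrary data. The \emph{edge coefficient} of a field is the amplitude of its inverse square root singularity; see Definition~\ref{d:coef}.

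\begin{theorem}[Kutta condition]\label{T:kutta}
Let $\Omega$ be sharp-edged. Let $\bu^j$ be Leray--Hopf solutions with viscosities $\nu_j\to0$ and $\sup_j\|\bu^j_0-\bU\|<\infty$. Suppose that $\bu^j\to\bu$ in $L^2((0,T)\times(\Omega\cap\mathcal O))$ for a neighborhood $\mathcal O$ of $\gamma$. If $\bu$ has an edge coefficient $k$, then $k=0$.
\end{theorem}

The dissipation is not assumed to vanish in this theorem. Finally, the failure of the inviscid limit does not require singular initial data. For a bounded simply connected $\Omega\subset\R^2$, a \emph{Yudovich solution} is a field $\bu\in L^\infty(0,T;\cH)$ whose vorticity $\omega=\curl\bu$ is bounded and solves $\partial_t\omega+\dv(\omega\bu)=0$, $\omega(0)=\curl\bu_0$, in the sense of distributions. Such solutions exist \cite{GL}. The uniqueness theorem of \cite{AN} does not cover edges, so our statement applies to all of them.

\begin{theorem}[smooth data]\label{T:smooth}
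Let $\Omega\subset\R^2$ be bounded, simply connected and sharp-edged. For every $\bu_0$ in an open dense subset of $\cD$ and every $T>0$, no sequence of Leray--Hopf solutions with datum $\bu_0$ and $\nu_j\to0$ converges in the sense of distributions on $(0,T)\times\Omega$ to a Yudovich solution with datum $\bu_0$.
\end{theorem}

Our method starts from an idea of Antil--Nochetto--Sodr\'e \cite{ANS} for the stationary Stokes system. They flatten the boundary by extending and cutting off its graph function so that the resulting map has two derivatives. The Piola transform then preserves divergence, tangency and first order regularity simultaneously. We do this with a different extension on each side of the edge, which collapses the body onto a slit. We combine it with boundary layer correctors in the manner of Kato \cite{Kato} and with background flows in the manner of Hopf \cite{Ho} and Doering--Constantin \cite{DC}.

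The zero angle of the edge and the bounded curvature of its faces are both used. We make no claim for smooth bodies, for wedges, or for Joukowski cusps, whose curvature is unbounded. Also, \eqref{lower} does not imply that $W$ grows linearly for large times.

After fixing notation, we proceed as follows.
\begin{description}
\item[\S\ref{s:piola}] flattens the edge, constructs the sliding test field and computes the suction.
\item[\S\ref{s:potential}] describes potential flows near the edge.
\item[\S\ref{s:upper}] builds a background flow and proves \eqref{upper}.
\item[\S\ref{s:kutta}] bounds the friction near the edge and proves Theorem~\ref{T:kutta} and \eqref{lower}.
\item[\S\ref{s:smooth}] proves Theorem~\ref{T:smooth}.
\item[\S\ref{s:navier}] treats Navier slip with arbitrary friction.
\end{description}

\section{Notation}\label{s:notation}
We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of the viscosity, of time and of the length scales $\ell,\delta,\rho$ used below. We fix $\chi\in C^\infty(\R;[0,1])$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

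\begin{definition}[sharp-edged domain]\label{d:domain}
Let $\Omega\subset\R^d$ be open and connected, with compact boundary. Let $\gamma\subset\partial\Omega$ be nonempty, and either finite $(d=2)$ or a finite disjoint union of smooth simple closed curves $(d=3)$. We say that $\Omega$ is \emph{sharp-edged}, with edge $\gamma$, if the following hold.
\begin{enumerate}
\item[(a)] Near each point of $\partial\Omega\setminus\gamma$, the boundary is a smooth hypersurface, with $\Omega$ on one or both sides.
\item[(b)] There are a smooth orthonormal frame $\be_1(s),\be_2(s)$ normal to $\gamma$ and functions $h_-\le h_+$ in $C^\infty(\gamma\times[0,1])$, with $h_\pm(s,\xi_1)=O(\xi_1^2)$, such that for $s\in\gamma$ and small $\xi\in\R^2$
\[
s+\xi_1\be_1(s)+\xi_2\be_2(s)\notin\Omega\iff \xi_1\ge0,\ \ h_-(s,\xi_1)\le\xi_2\le h_+(s,\xi_1).
\]
\end{enumerate}
\end{definition}

A plate corresponds to $h_-=h_+$. We denote by $\Sigma$ the surface $\partial\Omega\setminus\gamma$, with two-sided points counted twice, and by $\bn$ its unit normal pointing into $\Omega$.

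The reference domain is the slit tube
\[
Q_\rho:=\{(s,\xi):\ s\in\gamma,\ \xi=(r\cos\theta,r\sin\theta),\ 0<r<\rho,\ 0<\theta<2\pi\}.
\]
If $d=3$, we use arclength on $\gamma$. If $d=2$, integrals over $\gamma$ are sums, and $s$-components and $s$-derivatives are absent. For a function of $\xi$, the field $\nabla^\perp f:=(-\partial_2f,\partial_1f)$ is understood to have zero $s$-component. The model singularity is
\[
S:=r^{1/2}\cos\tfrac\theta2,\qquad \nabla_\xi S=\tfrac12r^{-1/2}\big(\cos\tfrac\theta2,\sin\tfrac\theta2\big).
\]
It is harmonic and has zero normal derivative on both sides of the slit.

\section{Sharp Edges and the Piola Transform}\label{s:piola}

\subsection{Flattening the Edge}
We extend the two graph functions by
\[
E(s,\xi):=h_\pm(s,\xi_1)\,\chi(|\xi_2|/\xi_1)\quad\text{if }\xi_1>0,\ \pm\xi_2>0,\qquad E:=0\quad\text{if }\xi_1\le0,
\]
and define
\[
\Psi(s,\xi):=s+\xi_1\be_1(s)+\big(\xi_2+E(s,\xi)\big)\be_2(s),\qquad N_\rho:=\Psi(Q_\rho).
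\]
Let $\bm R(s)$ be the orthogonal matrix whose columns are the unit tangent of $\gamma$ (if $d=3$), $\be_1(s)$ and $\be_2(s)$.

\begin{lemma}[$W^2_\infty$-diffeomorphism]\label{l:flat}
For small $r_0$, the map $\Psi$ is a smooth diffeomorphism of $Q_{r_0}$ onto a subset of $\Omega$ that contains all points of $\Omega$ close to $\gamma$. For $r>0$ it extends smoothly to each side of the slit and maps that side to the corresponding face. Moreover, $\dist(\Psi,\gamma)=r+O(r^2)$ and
\begin{equation}\label{Psi}
|\nabla\Psi-\bm R|\lesssim r,\qquad |\nabla^j\Psi|\le C_j\,r^{2-j}\quad(j\ge2).
\end{equation}
\end{lemma}
\begin{proof}
On the support of $E$ we have $|\xi_2|\le2\xi_1$, so $\xi_1$ is comparable to $r$. The functions $h_\pm/\xi_1^2$ are smooth and the cutoff is homogeneous of degree zero. Hence $|\nabla^jE|\le C_jr^{2-j}$ for all $j\ge0$, which gives the estimates. For fixed $s$ and small $\xi_1>0$, the function $\xi_2\mapsto\xi_2+E$ has derivative $1+O(\xi_1)$. It therefore maps $(0,\infty)$ bijectively onto $(h_+,\infty)$, and $(-\infty,0)$ bijectively onto $(-\infty,h_-)$. The remaining claims follow from Definition~\ref{d:domain}(b) and the tubular neighborhood theorem.
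\end{proof}

We fix such an $r_0\le1$, with $\overline{N_{r_0}}\not\supset\Omega$. The length $\ell$ will always satisfy $0<\ell\le\ell_0$, where $\ell_0\le r_0/8$ is a small constant.

\subsection{Piola Transform and Edge Suction}
Let $J:=|\det\nabla\Psi|$ and $\bm P:=J^{-1}\nabla\Psi$. Fields $\bv$ on $N_{r_0}$ and $\hat\bv$ on $Q_{r_0}$ are Piola transforms of each other if $\bv\circ\Psi=\bm P\hat\bv$. In that case $\dv\hat\bv=J\,(\dv\bv)\circ\Psi$, and $\bv$ is tangent to the faces exactly when $\hat\bv$ is tangent to the slit. By \eqref{Psi} we have $J=1+O(r)$, $\bm P=\bm R+O(r)$ and $|\nabla\bm P|\lesssim1$. The chain rule gives
\begin{equation}\label{grad}
(\nabla\bv)\circ\Psi=\bm R\,(\nabla\hat\bv)\,\bm R^\top+O\big(r|\nabla\hat\bv|+|\hat\bv|\big).
\end{equation}
We regard $s,r,\theta$ also as functions on $N_{r_0}$, and define $\bS$ there by $\bS\circ\Psi=\bm R\nabla S$.

\begin{definition}[edge coefficient]\label{d:coef}
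A field $\bu$ has \emph{edge coefficient} $k\in L^2((0,T)\times\gamma)$ if
\[
\lim_{\ell\to0}\frac1\ell\int_0^T\!\!\int_{N_\ell}|\bu-k(t,s)\bS|^2=0 .
\]
\end{definition}

The \emph{sliding field} $\bphi_\ell$ is the Piola transform of
\[
\hat\bphi_\ell:=\nabla^\perp\big(\xi_2\,\chi(r/\ell)\big),
\]
extended by zero outside $N_{2\ell}$. It is solenoidal and tangent to both faces, and it tends to $-\be_1$ at the edge. By \eqref{grad}, $|\bphi_\ell|\lesssim1$ and $|\nabla\bphi_\ell|\lesssim\ell^{-1}$.

\begin{lemma}[edge suction]\label{l:suction}
Let $k\in L^2(\gamma)$, $\bv\in L^2(N_{2\ell})$ and $\epsilon^2:=\ell^{-1}\|\bv-k\bS\|^2_{L^2(N_{2\ell})}$. Then
\[
\Big|\int_\Omega\bv\otimes\bv:\nabla\bphi_\ell-\frac\pi4\|k\|_{L^2(\gamma)}^2\Big|\lesssim\ell\|k\|_{L^2(\gamma)}^2+\epsilon\|k\|_{L^2(\gamma)}+\epsilon^2 .
\]
\end{lemma}
\begin{proof}
We have $\|k\bS\|^2_{L^2(N_{2\ell})}\lesssim\ell\|k\|_{L^2(\gamma)}^2$. Replacing $\bv$ by $k\bS$ thus costs the last two terms. By \eqref{grad}, $J(\nabla\bphi_\ell)\circ\Psi=\bm R\,\nabla\hat\bphi_\ell\,\bm R^\top+O(1)$, so passing to $Q_{2\ell}$ costs the first term. It remains to show that
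\[
\int_{\R^2}\nabla S\otimes\nabla S:\nabla\hat\bphi_\ell\,d\xi=\frac\pi4 .
\]
Since $\dv\hat\bphi_\ell=0$, we may replace $\nabla S\otimes\nabla S$ by $\bm M:=\nabla S\otimes\nabla S-\frac12|\nabla S|^2\bm I$, which is divergence free off the slit. We integrate by parts over the slit region $r>\ell$, outside of which $\nabla\hat\bphi_\ell=0$. The slit contributes nothing, because $\nabla S$ and $\hat\bphi_\ell$ are both tangent to it. On the circle $r=\ell$ we have $\hat\bphi_\ell=(-1,0)$, and the outer normal is $-(\cos\theta,\sin\theta)$. The boundary integrand there is
\[
\frac1{4\ell}\Big(\cos^2\frac\theta2-\frac12\cos\theta\Big)=\frac1{8\ell},
\]
and its integral is $\pi/4$.
\end{proof}

\section{Potential Flow near an Edge}\label{s:potential}
In any open set, $\cH^\perp$ consists of the gradients that lie in $L^2$ \cite[Chapter III]{Ga}. Hence $\uE=\bU+\nabla\Phi$ with $\nabla\Phi\in L^2(\Omega)$, and
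\begin{equation}\label{neumann}
\int_\Omega\uE\cdot\nabla p=0\qquad\text{for all }p\in H^1(\Omega)\text{ with bounded support}.
\end{equation}
Thus $\uE$ is harmonic, smooth up to $\Sigma$ and tangent to $\Sigma$. The form of its edge singularity is well known for cracks \cite{CDD}. We include a proof that also covers cusps.

\begin{proposition}[edge expansion]\label{p:edge}
Let $\bv\in L^2(N_{r_0})$ be a gradient such that $\int\bv\cdot\nabla p=0$ for all $p\in H^1(N_{r_0})$ vanishing near $r=r_0$. There is $k\in C(\gamma)$ such that
\begin{equation}\label{expansion}
|\bv-k\bS|\le C,\qquad|\nabla\bv|\le Cr^{-3/2}\qquad\text{in }N_{r_0/2}.
\end{equation}
\end{proposition}
\begin{proof}
Let $f$ be the potential of $\bv$ composed with $\Psi$. It solves the conormal problem for $\dv(\bm A\nabla f)=0$ in $Q_{r_0}$, where $\bm A=J(\nabla\Psi)^{-1}(\nabla\Psi)^{-\top}$. By \eqref{Psi}, $|\nabla^j(\bm A-\bm I)|\le C_jr^{1-j}$ for $j\ge0$.

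Fix $s_0\in\gamma$, and let $\mathsf B_\rho$ be the slit ball of small radius $\rho$ about $(s_0,0)$. Consider the Hilbert seminorm
\[
[g]_\rho:=\|\nabla g\|_{L^2(\mathsf B_\rho)}\big/\|\nabla S\|_{L^2(\mathsf B_\rho)},\qquad \|\nabla S\|^2_{L^2(\mathsf B_\rho)}=c_d\,\rho^{d-1}.
\]
Let $k_\rho(g)S$ be the orthogonal projection of $g$ onto the span of $S$, and let $e_\rho(g):=[g-k_\rho(g)S]_\rho$.

\step{1} Let $g\in H^1(\mathsf B_\rho)$ be harmonic with zero Neumann data on the slit. Separation of variables expands $g$ in homogeneous solutions with angular factor $\cos(m\theta/2)$, $m=0,1,\dots$. Their degrees are $m/2$ if $d=2$, and $m/2+j$ with $j=0,1,\dots$ if $d=3$. Their gradients are mutually orthogonal on every concentric ball. The only term with degree in $(0,1)$ is a multiple of $S$. Therefore
\[
k_{\rho/2}(g)=k_\rho(g),\qquad e_{\rho/2}(g)\le2^{-1/2}e_\rho(g).
\]

\step{2} Choose $g$ as in Step 1, with $g=f$ on the sphere. Testing both equations with $f-g$ gives $[f-g]_\rho\le C\rho[f]_\rho$. Consequently $[f]_{\rho/2}\le(1+C\rho)[f]_\rho$ and
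\[
|k_{\rho/2}(f)-k_\rho(f)|\le C\rho[f]_\rho,\qquad e_{\rho/2}(f)\le2^{-1/2}e_\rho(f)+C\rho[f]_\rho .
\]
We iterate along dyadic radii. This shows that $[f]_\rho$ is bounded, that $k_\rho(f)=k(s_0)+O(\rho)$ for some number $k(s_0)$, and that $e_\rho(f)\le C\rho^{1/2}$. Hence the mean of $|\nabla(f-k(s_0)S)|^2$ over $\mathsf B_\rho$ is bounded, uniformly in $\rho$ and $s_0$.

\step{3} The function $f_1:=f-k(s_0)S$ solves the conormal problem for
\[
\dv\big(\bm A\nabla f_1+k(s_0)(\bm A-\bm I)\nabla S\big)=0 .
\]
Rescale the slit shell $\{|s-s_0|<\rho,\ \rho/2<r<2\rho\}$ to unit size. The coefficients are then uniformly smooth up to each side of the slit. Interior and boundary Schauder estimates, together with Step 2, give $|\nabla f_1|+\rho|\nabla^2f_1|\le C$ at $s=s_0$, $r=\rho$. This and \eqref{Psi} imply \eqref{expansion}. Finally, $k$ is continuous because it is the uniform limit of $2r^{1/2}\partial_2f(\cdot,-r,0)$ as $r\to0$.
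\end{proof}

In particular, $\uE$ is unbounded if and only if its coefficient satisfies $\|k\|_{L^2(\gamma)}>0$.

\begin{corollary}[positive stream functions]\label{c:positive}
Let $d=2$, and let $g\in H^1(N_{r_0})$ be positive, harmonic, and tend to zero at $\partial\Omega$. Then $\nabla^\perp g=k\bS+O(1)$ near $\gamma$, with $k(s)\neq0$ for every $s\in\gamma$.
\end{corollary}
\begin{proof}
The field $\nabla^\perp g$ is the gradient of a harmonic conjugate of $g$. It satisfies the hypothesis of Proposition~\ref{p:edge} because $g$ vanishes on the faces. Near $s$, the domain contains a closed sector of opening $3\pi/2$ with its vertex $s$ removed. The maximum principle gives $g\ge cr^{2/3}$ on the bisector. So $\nabla g$ is unbounded near $s$, and $k(s)\ne0$.
\end{proof}

\begin{lemma}[singular potential flows]\label{l:unbounded}
The flow $\uE$ is unbounded in each of the following cases.
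\begin{enumerate}
\item[(i)] $K\subset\{x_d=0\}$ is a flat plate and $U_d\ne0$.
\item[(ii)] $d=2$, $K$ is compact and connected, and $\bU$ lies outside a certain line through the origin.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $[\Phi]$ be the upper trace of $\Phi$ on $K$ minus the lower one. Since $\nabla\Phi=(\mathbb P-\bm I)\bU_0$, we have
\[
I:=\|\nabla\Phi\|^2=-\int_\Omega\bU_0\cdot\nabla\Phi=U_d\int_K[\Phi].
\]
Suppose that $\nabla\Phi$ is bounded, and integrate the identity
\[
\dv\big((x\cdot\nabla\Phi)\nabla\Phi-\tfrac12|\nabla\Phi|^2x\big)=(1-\tfrac d2)|\nabla\Phi|^2
\]
over $\Omega$. The edge contributes nothing by boundedness, and infinity contributes nothing because $\nabla\Phi\in L^2$. As $\partial_d\Phi=-U_d$ on $K$ and $[\Phi]=0$ on $\gamma$, we obtain
\[
(1-\tfrac d2)I=U_d\int_Kx\cdot\nabla[\Phi]=-(d-1)I .
\]
Thus $I=0$, which contradicts $\partial_d\Phi=-U_d$.

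(ii) Let $F(z)=z+O(1)$ map $\Omega$ conformally onto $\{|\zeta|>a\}$. In complex notation, $\overline{u_E}=(\overline U-Ua^2F^{-2})F'$. The streams for which this is bounded form a real subspace. If that subspace contained both $1$ and $i$, then $F'$ would be bounded. This contradicts Corollary~\ref{c:positive} with $g=\log|F/a|$.
\end{proof}

\begin{lemma}[d'Alembert's paradox]\label{l:dalembert}
In an exterior sharp-edged domain, $\int_\Omega\uE\otimes\uE:\nabla\bU_0=0$.
\end{lemma}
\begin{proof}
The integral does not depend on the choice of $\bU_0$, because $\uE\cdot\nabla\uE$ is a gradient. It equals
\[
\int_\Omega\uE\cdot\nabla(\bU\cdot\bU_0)+\int_\Omega(\bU\cdot\nabla\bU_0)\cdot\nabla\Phi+\int_\Omega\nabla\Phi\otimes\nabla\Phi:\nabla\bU_0 .
\]
The first term vanishes by \eqref{neumann}, and the second because $\bU\cdot\nabla\bU_0\in\cD$. If $\bU_0=\bU$ on a large ball about the origin, replacing $\bU_0$ by $\bU_0(\cdot/\rho)$ makes the third term $O(1/\rho)$ as $\rho\to\infty$.
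\end{proof}

\section{The Upper Bound}\label{s:upper}
In this section $\Omega$ is an exterior domain. We modify $\uE$ first at the edge and then along the faces. Both modifications are made in flat coordinates.

\begin{lemma}[background flow]\label{l:background}
For $0<\nu\le\ell\le\ell_0$ there is a smooth field $\bV\in\bU-\bU_0+\cV$ such that
\begin{equation}\label{V1}
\|\bV-\uE\|^2\lesssim\ell,\qquad\nu\|\nabla\bV\|^2\lesssim\ell^{-1/2},
\end{equation}
and, for all $\bw\in\cV$,
\begin{equation}\label{V2}
\Big|\int_\Omega\big((\bV+\bw)\cdot\nabla\bV\big)\cdot\bw\Big|\le\frac\nu8\|\nabla\bw\|^2+C\ell^{-3/2}\big(\|\bw\|^2+\ell\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $\varrho$ be smooth and positive on $\R^d\setminus\gamma$, equal to $\dist(\cdot,\gamma)$ near $\gamma$, and constant near infinity. By \eqref{expansion}, $|\uE|\lesssim\varrho^{-1/2}$ and $|\nabla\uE|\lesssim\varrho^{-3/2}$ in $\Omega$. Away from $\gamma$ we also have $\uE-\bU\in H^1$.

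\step{1} \emph{The edge.} Let $\hat u_s,\hat u_r,\hat u_\theta$ be the cylindrical components of the Piola transform $\hat\bu$ of $\uE$. Put
\[
m(s,r):=\int_{|\xi|<r}\hat u_s\,d\xi,\qquad\bar u(s,r):=\frac1{2\pi}\int_0^{2\pi}\hat u_r\,d\theta .
\]
The field $\hat\bu$ is solenoidal, tangent to the slit and $O(r^{-1/2})$. The divergence theorem therefore gives $\partial_sm=-2\pi r\bar u$. If $d=2$, this reads $m=\bar u=0$. It follows that $|m|\lesssim r^{3/2}$ and $|\nabla m|\lesssim r^{1/2}$.

Let $\eta(r):=1-\chi(r/\ell)$, and define $\hat{\bm q}$ by
\[
\hat q_s:=-\frac{\eta'm}{2\pi r},\qquad\hat q_r:=0,\qquad\hat q_\theta:=r\eta'\int_0^\theta(\hat u_r-\bar u)\,d\theta' .
\]
Then $\dv\hat{\bm q}=\eta'\hat u_r=\dv(\eta\hat\bu)$, and $\hat q_\theta$ vanishes at $\theta=0$ and $\theta=2\pi$. Let $\bv$ be the Piola transform of $\eta\hat\bu-\hat{\bm q}$ in $N_{2\ell}$, and let $\bv=\uE$ elsewhere. This field is smooth up to $\Sigma$, solenoidal and tangent to $\Sigma$. It satisfies
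\begin{equation}\label{v}
\bv=0\ \text{ in }N_\ell,\qquad|\bv|\lesssim\varrho^{-1/2},\qquad|\nabla\bv|\lesssim\varrho^{-3/2}.
\end{equation}

\step{2} \emph{The faces.} The faces are smooth up to $\gamma$. Hence, for small $c_0$, the map $\Theta(x',y):=x'+y\bn(x')$ is a diffeomorphism from $\{x'\in\Sigma,\ 0<y<c_0\varrho(x')\}$ into $\Omega$. Its first two derivatives and $(\nabla\Theta)^{-1}$ are bounded, and $\varrho\circ\Theta$ is comparable to $\varrho(x')$. For a small $\kappa>0$, set
\[
\delta(x'):=\kappa\nu\varrho(x')^{1/2},\qquad L:=\Theta\big(\{\varrho(x')>\ell/2,\ 0<y<2\delta(x')\}\big).
\]
Since $\nu\le\ell$, we have $\delta\lesssim\kappa\varrho$ on this set, so $L$ is well defined. Until $\kappa$ is fixed, implicit constants do not depend on it.

Let $\tilde\bv=(\tilde\bv',\tilde v_y)$ be the Piola transform of $\bv$ under $\Theta$, and let $\bm a:=\int_0^y\tilde\bv'\,dy'$. Since $\tilde\bv$ is solenoidal and $\tilde v_y=0$ at $y=0$, we have $\tilde\bv=(\partial_y\bm a,-\dv_\Sigma\bm a)$. With $\sigma:=1-\chi(y/\delta)$, define
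\[
\tilde\bV:=\big(\partial_y(\sigma\bm a),-\dv_\Sigma(\sigma\bm a)\big)=\sigma\tilde\bv+\big(\bm a\,\partial_y\sigma,-\bm a\cdot\nabla_\Sigma\sigma\big).
\]
Let $\bV$ be the Piola transform of $\tilde\bV$ in $L$, and let $\bV=\bv$ elsewhere. The two definitions match smoothly: $\sigma=1$ for $y\ge2\delta$, and $\bv$ vanishes on the fibers of $L$ with $\varrho(x')<3\ell/4$.

Thus $\bV$ is smooth and solenoidal, and it vanishes near $\partial\Omega$. The field $\bV-\bU+\bU_0$ extends by zero to a solenoidal element of $H^1(\R^d)$ that vanishes near $K$. Cutting it off at infinity, correcting the divergence on annuli with the Bogovski\u{\i} operator \cite[Chapter III]{Ga} and mollifying shows that it lies in $\cV$.

In $L$ we have $|\bm a|\lesssim\delta\varrho^{-1/2}$, $|\nabla\bm a|\lesssim\varrho^{-1/2}$ and $|\nabla^j\sigma|\lesssim\delta^{-j}$ for $j\le2$. Therefore
\begin{equation}\label{VL}
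|\bV|\lesssim\varrho^{-1/2},\qquad|\nabla\bV|\lesssim\varrho^{-1/2}\delta^{-1}\lesssim\kappa\nu\delta^{-2}\qquad\text{in }L.
\end{equation}

\step{3} \emph{The estimates.} We use $\int_\Sigma\varrho^{-1/2}\lesssim1$ and $\int_{\Sigma\cap\{\varrho>\ell/2\}}\varrho^{-3/2}\lesssim\ell^{-1/2}$. From \eqref{v} and \eqref{VL},
\[
\|\bV-\uE\|^2\lesssim\ell+\nu,\qquad\nu\|\nabla\bV\|^2\lesssim\frac\nu\ell+\frac1{\kappa\ell^{1/2}},\qquad\int_L\varrho^{-2}\lesssim\kappa\nu\ell^{-1/2}.
\]
Poincar\'e's inequality on the fibers of $L$ gives $\|\bw/\delta\|_{L^2(L)}\lesssim\|\nabla\bw\|$. Hence
\[
\int_\Omega|\nabla\bV||\bw|^2\lesssim\kappa\nu\|\nabla\bw\|^2+\ell^{-3/2}\|\bw\|^2 .
\]
Since $\bw\perp\nabla|\bV|^2$, we may replace $\bV\cdot\nabla\bV$ in \eqref{V2} by $(\nabla\bV-\nabla\bV^\top)\bV$. This expression vanishes outside $L\cup N_{2\ell}$, where $\bV=\uE$ is a gradient. Thus
\begin{align*}
\Big|\int_\Omega(\bV\cdot\nabla\bV)\cdot\bw\Big|&\lesssim\int_L\frac{|\bw|}{\varrho\,\delta}+\ell^{-2}\int_{N_{2\ell}}|\bw|
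\lesssim(\kappa\nu\ell^{-1/2})^{1/2}\|\nabla\bw\|+\ell^{-1}\|\bw\|\\
&\lesssim\kappa\nu\|\nabla\bw\|^2+\ell^{-3/2}\big(\|\bw\|^2+\ell\big).
\end{align*}
Fixing $\kappa$ small enough gives \eqref{V1} and \eqref{V2}.
\end{proof}

\begin{proposition}[uniform energy bound]\label{p:upper}
If $0<\nu\le\ell\le\ell_0$, every Leray--Hopf solution satisfies
\begin{equation}\label{gronwall}
\|\bu(t)-\uE\|^2+D(t)\le C\big(\|\bu_0-\uE\|^2+\ell\big)\exp\big(Ct\ell^{-3/2}\big).
\end{equation}
If $\bu_0=\uE$, then $W(t)$ obeys the same bound.
\end{proposition}
\begin{proof}
Write the convective term of $\cR_t(\bphi)$ as $-\int_0^t\int_\Omega(\bu\cdot\nabla\bu)\cdot\bphi$. Then $\cR_t$ is continuous in $H^1$ and vanishes on $\cV$, so $W(t)=\cR_t(\bU-\bV)$. Let $\bw:=\bu-\bV$. By antisymmetry of the convective form,
\begin{equation}\label{WV}
W(t)=\int_\Omega(\bu(t)-\bu_0)\cdot(\bV-\bU)+\int_0^tI,\qquad I:=\int_\Omega\nu\nabla\bu:\nabla\bV-(\bu\cdot\nabla\bV)\cdot\bw .
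\end{equation}
Inserting this in \eqref{LH} yields
\[
\tfrac12\|\bw(t)\|^2+D(t)\le\tfrac12\|\bw(0)\|^2+\int_0^tI .
\]
Lemma~\ref{l:background} and Young's inequality give $|I|\le\frac\nu2\|\nabla\bu\|^2+C\ell^{-3/2}(\|\bw\|^2+\ell)$. Now \eqref{gronwall} follows from Gronwall's lemma and \eqref{V1}, and $\int_0^t|I|$ obeys the same bound.

Let $\bu_0=\uE$. Since $\bu(t)-\uE\in\cH$ is orthogonal to $\uE-\bU$, the first term in \eqref{WV} is at most $\|\bu(t)-\uE\|\,\|\bV-\uE\|$. This proves the bound on $W$.
\end{proof}

Choosing $\ell=\ell_0T^{2/3}$ proves \eqref{upper}.

\section{The Kutta Condition and the Lower Bound}\label{s:kutta}
The field $\bphi_\ell$ is not an admissible test function, because it slips along the wall. The cost of correcting it represents the friction near the edge.

\begin{proposition}[momentum balance at the edge]\label{p:balance}
If $\nu^2\le\ell\le\ell_0$, every Leray--Hopf solution satisfies
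\begin{multline}\label{balance}
\Big|\int_0^T\!\!\int_\Omega\bu\otimes\bu:\nabla\bphi_\ell\Big|\\
\lesssim\ell\,\|\bu(T)-\bu_0\|+\ell^{1/2}D(T)+\big(\ell^{1/2}D(T)\,T\big)^{1/2}.
\end{multline}
\end{proposition}
\begin{proof}
Let $\delta:=\nu\ell^{1/2}$, so that $\delta\le\ell$. Let $\bz$ be the Piola transform of
\[
\hat\bz:=\nabla^\perp\big(\xi_2\,\chi(r/\ell)\,\chi(|\xi_2|/\delta)\,\chi(-\xi_1/\delta)\big).
\]
Then $\hat\bz=\hat\bphi_\ell$ near the closed slit, so $\bphi_\ell-\bz\in\cD$. The field $\bz$ vanishes outside the image $Z\subset N_{3\ell}$ of $\{-2\delta<\xi_1<2\ell,\ |\xi_2|<2\delta\}\cap Q_{r_0}$, and $|Z|\lesssim\ell\delta$. By \eqref{grad}, $|\bz|\lesssim1$ and $|\nabla\bz|\lesssim\delta^{-1}$. Consequently
\begin{equation}\label{test}
\|\bphi_\ell-\bz\|\lesssim\ell,\qquad\nu\|\nabla(\bphi_\ell-\bz)\|^2\lesssim\nu\ell/\delta=\ell^{1/2}.
\end{equation}

The field $\bu\circ\Psi$ vanishes on both sides of the slit. We apply Poincar\'e's inequality in $\xi_2$ where $\xi_1>0$, and its scaled version on the slit square $(-2\delta,2\delta)^2$. This gives $\int_Z|\bu|^2\lesssim\delta^2\|\nabla\bu\|^2$, and hence
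\begin{equation}\label{conv}
\int_0^T\!\!\int_\Omega|\bu|^2|\nabla\bz|\lesssim\delta\int_0^T\|\nabla\bu\|^2=\ell^{1/2}D(T).
\end{equation}
Insert \eqref{test} and \eqref{conv} in $\cR_T(\bphi_\ell-\bz)=0$ and use the Cauchy--Schwarz inequality to obtain \eqref{balance}.
\end{proof}

\subsection{Proof of Theorem~\ref{T:kutta}}
The quantities $\|\bu^j(T)-\bu^j_0\|$ and $D(T)$ are bounded as $j\to\infty$. This follows from \eqref{LH} if $\Omega$ is bounded, and from \eqref{gronwall} with $\ell=\ell_0$ otherwise. Fix a small $\ell$. Since $\nabla\bphi_\ell$ is bounded, convergence in $L^2$ suffices to pass to the limit in \eqref{balance}:
\[
\Big|\int_0^T\!\!\int_\Omega\bu\otimes\bu:\nabla\bphi_\ell\Big|\le C\ell^{1/4},
\]
with $C$ independent of $\ell$. By Lemma~\ref{l:suction} and Definition~\ref{d:coef}, the left side tends to $\frac\pi4\|k\|^2_{L^2((0,T)\times\gamma)}$ as $\ell\to0$. Hence $k=0$. \hfill$\Box$

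\subsection{Proof of Theorem~\ref{T:drag}}
In view of \eqref{energy} and \S\ref{s:upper}, only the first inequality in \eqref{lower} remains. Let $k\not\equiv0$ be the coefficient of $\uE$ from Proposition~\ref{p:edge}, and set
\[
\mu^2:=\frac1{\ell T}\int_0^T\|\bu-\uE\|^2_{L^2(N_{2\ell})}\,dt .
\]
By \eqref{expansion}, $\|\uE-k\bS\|^2_{L^2(N_{2\ell})}\lesssim\ell^2$. We apply Lemma~\ref{l:suction} to $\bu(t)$, average in time and use \eqref{balance}. For $\nu^2\le\ell\le\ell_0$ this gives
\begin{equation}\label{master}
1\lesssim\mu+\mu^2+\ell^{1/2}+\frac\ell T\|\bu(T)-\uE\|+\frac{\ell^{1/2}D(T)}T+\Big(\frac{\ell^{1/2}D(T)}T\Big)^{1/2}.
\end{equation}
Let $B$ be a ball containing $N_{r_0}$ and the support of $\bU_0$.

\step{1} \emph{Short times.} Let $T\le1$, $\ell=\epsilon T^{2/3}$ with $\epsilon\le\ell_0$, and $\nu\le\ell$. By \eqref{energy} and \eqref{upper}, $\|\bu(T)-\uE\|^2+D(T)\lesssim T^{2/3}$, with a constant independent of $\epsilon$. The last four terms of \eqref{master} are therefore $O(\epsilon^{1/4})$. Fixing $\epsilon$ small, we find $\mu\gtrsim1$. This is \eqref{lower}, even with $\Omega\cap B$ replaced by the tube $N_{2\ell}$ of radius comparable to $T^{2/3}$.

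\step{2} \emph{Long times.} Let $T\ge1$. Fix $\ell$ so small that the term $\ell^{1/2}$ in \eqref{master} can be absorbed, and let $\nu\le\ell$. Constants may now depend on $\ell$. Put
\[
\alpha^2:=\frac1T\int_0^T\|\bu-\uE\|^2_{L^2(\Omega\cap B)}\,dt,\qquad\tau:=\frac1T+\alpha+\alpha^2+\nu .
\]
In $W(T)=\cR_T(\bU_0)$ we integrate the viscous term by parts and use Lemma~\ref{l:dalembert}. This gives
\[
W(T)\lesssim\|\bu(T)-\uE\|+T(\alpha+\alpha^2+\nu).
\]
By \eqref{energy} and Young's inequality, $\|\bu(T)-\uE\|^2+D(T)\lesssim T\tau$. Since $\mu\lesssim\alpha$, inequality \eqref{master} yields $1\lesssim\tau+\tau^{1/2}$. Hence there is $T_1$ such that $\alpha\gtrsim1$ whenever $T\ge T_1$ and $\nu$ is small. For $1\le T\le T_1$, restrict the time integral to $[0,1]$ and use Step 1. \hfill$\Box$

\section{Smooth Initial Data}\label{s:smooth}
We now prove Theorem~\ref{T:smooth}. A datum in $\cD$ satisfies the Kutta condition. We show that for generic data the Euler flow violates it at once.

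Let $F$ map $\Omega$ conformally onto the unit disc $\bbD$, with its zero outside $\overline{N_{r_0}}$. Corollary~\ref{c:positive}, applied to $-\log|F|$, gives
\begin{equation}\label{F}
\nabla^\perp\log|F|=k_0(s)\bS+O(1),\qquad k_0(s)\ne0 .
\end{equation}
Thus $|F'|$ is comparable to $r^{-1/2}$ near $\gamma$. Elsewhere it is comparable to $1$, by boundary regularity and Hopf's lemma. It follows that $G:=F^{-1}$ has a bounded derivative. Moreover, for each $s\in\gamma$ there is $\zeta_s\in\partial\bbD$ with $|F-\zeta_s|\lesssim r^{1/2}$ near $s$. Let
\[
p_s(\zeta):=\frac{1-|\zeta|^2}{2\pi|\zeta-\zeta_s|^2}
\]
be the Poisson kernel with pole $\zeta_s$. For $\bv\in\cD$ define
\[
q_s(\bv):=\int_\Omega(\curl\bv)\,\bv\cdot\nabla(p_s\circ F)=-\int_\Omega\bv\otimes\bv:\nabla\nabla^\perp(p_s\circ F).
\]

\begin{lemma}[genericity]\label{l:generic}
The set $\{\bv\in\cD:q_s(\bv)\ne0\}$ is open and dense in $\cD$.
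\end{lemma}
\begin{proof}
Since $q_s$ is a continuous quadratic form, it suffices to show that it is not identically zero. The function $g:=p_s\circ F$ is harmonic and unbounded, so its trace-free Hessian is nonzero somewhere. Hence there are a unit vector $\be$ and a disc in $\Omega$ on which $\be\otimes\be:\nabla\nabla^\perp g$ has a strict sign. Take a smooth $a\not\equiv0$ supported in this disc, and let $\bv_m:=m^{-1}\nabla^\perp\big(a\sin(m\,x\cdot\be^\perp)\big)$. As $m\to\infty$,
\[
q_s(\bv_m)\to-\frac12\int_\Omega a^2\,\be\otimes\be:\nabla\nabla^\perp g ,
\]
and this limit is not zero.
\end{proof}

\begin{lemma}[Yudovich solutions at the edge]\label{l:yudovich}
Every Yudovich solution with datum $\bu_0\in\cD$ conserves energy and has an edge coefficient $k$. If $k=0$, then $q_s(\bu_0)=0$ for all $s\in\gamma$.
\end{lemma}
\begin{proof}
\step{1} Since $\Omega$ is simply connected, $\bu=\nabla^\perp(\psi\circ F)$ with $\psi(t)\in H^1_0(\bbD)$. The Piola transform of $\bu$ under $G$ is $\bm b:=\nabla^\perp\psi$. With $\tilde\omega:=\omega\circ G$, a change of variables gives
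\begin{equation}\label{disc}
\Delta\psi=|G'|^2\tilde\omega,\qquad\frac d{dt}\int_{\bbD}p\,\Delta\psi=\int_{\bbD}\tilde\omega\,\bm b\cdot\nabla p\quad\forall p\in H_0^1(\bbD).
\end{equation}
The first equation shows that $\bm b$ is bounded in $C^{1/2}(\overline\bbD)$. The second shows that $\psi$ is Lipschitz in time with values in $H^1_0(\bbD)$. Hence $\bm b$ is continuous on $[0,T]\times\overline\bbD$, and $\tilde\omega$ is weakly-$*$ continuous in time. Taking $p=\psi(t)$ at almost every fixed time shows that $\|\bu(t)\|=\|\nabla\psi(t)\|_{L^2(\bbD)}$ is constant.

\step{2} The normal derivative of $\psi(t)$ at $\zeta_s$ is $\lambda_s(t):=\int_{\bbD}p_s\Delta\psi(t)$, and its tangential derivative is zero. Thus $\nabla\psi=\lambda_s(t)\nabla\log|\zeta|+O(|\zeta-\zeta_s|^{1/2})$ near $\zeta_s$. By \eqref{F},
\[
\bu=\lambda_s(t)k_0(s)\bS+O(r^{-1/4}).
\]
So $\bu$ has the edge coefficient $k(t,s)=\lambda_s(t)k_0(s)$.

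\step{3} Suppose that $k=0$. Then $\lambda_s\equiv0$ on $[0,T]$, and $|\bm b|\le C|\zeta-\zeta_s|^{1/2}$. In \eqref{disc} we take $p=p_s\,(1-\chi(|\zeta-\zeta_s|/\epsilon))$. Its gradient is bounded by $C|\zeta-\zeta_s|^{-2}$, uniformly in $\epsilon$. Dominated convergence as $\epsilon\to0$ gives
\[
0=\lambda_s(t)-\lambda_s(0)=\int_0^t\!\!\int_{\bbD}\tilde\omega\,\bm b\cdot\nabla p_s .
\]
The inner integral is continuous in time, because $\bm b\cdot\nabla p_s\in C([0,T];L^1(\bbD))$. It therefore vanishes at $t=0$, where it equals $q_s(\bu_0)$.
\end{proof}

To conclude, fix $s\in\gamma$ and take $\bu_0\in\cD$ with $q_s(\bu_0)\neq0$. Suppose that Leray--Hopf solutions $\bu^j$ with $\nu_j\to0$ converge in the sense of distributions to a Yudovich solution $\bu$, all with datum $\bu_0$. Since $\|\bu^j(t)\|\le\|\bu_0\|=\|\bu(t)\|$, the convergence is strong in $L^2((0,T)\times\Omega)$. Theorem~\ref{T:kutta} gives $k=0$, and Lemma~\ref{l:yudovich} gives $q_s(\bu_0)=0$, a contradiction. Together with Lemma~\ref{l:generic}, this proves Theorem~\ref{T:smooth}. \hfill$\Box$

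\section{Slip with Friction}\label{s:navier}
In smooth domains the inviscid limit is known to hold under the Navier condition with a fixed slip length \cite{CMR,IP}. At a sharp edge it fails even for perfect slip.

Let $\Omega$ be bounded, let $\beta\ge0$ be a constant, and put $\bm\varepsilon(\bu):=\frac12(\nabla\bu+\nabla\bu^\top)$. We impose
\begin{equation}\label{slip}
\bu\cdot\bn=0,\qquad2\nu\big(\bm\varepsilon(\bu)\bn\big)_{\rm tan}=\beta\bu\qquad\text{on }\Sigma .
\end{equation}
A Leray--Hopf solution is now a field $\bu\in C_w([0,\infty);\cH)\cap L^2_{\rm loc}([0,\infty);H^1(\Omega))$ such that
\[
\int_\Omega(\bu(t)-\bu_0)\cdot\bphi=\int_0^t\!\!\int_\Omega\big(\bu\otimes\bu-2\nu\bm\varepsilon(\bu)\big):\nabla\bphi-\beta\int_0^t\!\!\int_\Sigma\bu\cdot\bphi
\]
for all $t\ge0$ and $\bphi\in\cH\cap H^1(\Omega)$, and
\[
\tfrac12\|\bu(t)\|^2+\int_0^t\Big(2\nu\|\bm\varepsilon(\bu)\|^2+\beta\|\bu\|^2_{L^2(\Sigma)}\Big)\le\tfrac12\|\bu_0\|^2 .
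\]

\begin{theorem}[Navier slip]
For bounded $\Omega$, Theorems~\ref{T:kutta} and~\ref{T:smooth} remain valid under \eqref{slip}, for every sequence of friction coefficients $\beta_j\ge0$.
\end{theorem}
\begin{proof}
Redefine $D(T):=\int_0^T\big(\nu\|\nabla\bu\|^2+\beta\|\bu\|^2_{L^2(\Sigma)}\big)$. Since $\Omega$ is a finite union of Lipschitz domains, Korn's inequality $\|\nabla\bu\|\lesssim\|\bm\varepsilon(\bu)\|+\|\bu\|$ holds. Thus $D(T)\lesssim(1+\nu T)\|\bu_0\|^2$, uniformly in $\beta$. The proofs of both theorems use the viscous equations only through this bound, the energy inequality and \eqref{balance}. It therefore suffices to prove \eqref{balance} with a constant independent of $\beta$.

\step{1} \emph{Case $\beta\ge\ell^{-1/2}$.} We test with $\bphi_\ell-\bz$ as before, so no boundary term appears. Poincar\'e's inequality now reads
\[
\int_Z|\bu|^2\lesssim\delta^2\|\nabla\bu\|^2+\delta\|\bu\|_{L^2(\Sigma)}^2 .
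\]
Since $1\le\ell^{1/2}\beta$, the left side of \eqref{conv} is still $O(\ell^{1/2}D(T))$. The rest of the proof is unchanged.

\step{2} \emph{Case $\beta<\ell^{-1/2}$.} We test with $\bphi_\ell$ itself. It belongs to $\cH$ because it is the $L^2$ limit of $\bphi_\ell-\bz$ as $\delta\to0$. We have $\|\bphi_\ell\|\lesssim\ell$ and
\[
\nu\|\nabla\bphi_\ell\|^2+\beta\|\bphi_\ell\|^2_{L^2(\Sigma)}\lesssim\nu+\beta\ell\lesssim\ell^{1/2}.
\]
The Cauchy--Schwarz inequality again gives \eqref{balance}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AN} S.~Agrawal and A.~R. Nahmod, \emph{Uniqueness of the 2D Euler equation on rough domains}, J. Eur. Math. Soc. (2025); arXiv:2308.12926.
\bibitem{ANS} H.~Antil, R.~H. Nochetto, and P.~Sodr\'e, \emph{The Stokes problem with Navier slip boundary condition: Minimal fractional Sobolev regularity of the domain}, arXiv:1512.07936 (2015).
\bibitem{BS} S.~N. Brown and K.~Stewartson, \emph{Trailing-edge stall}, J. Fluid Mech., 42 (1970), pp.~561--584.
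\bibitem{CMR} T.~Clopeau, A.~Mikeli\'c, and R.~Robert, \emph{On the vanishing viscosity limit for the 2D incompressible Navier--Stokes equations with the friction type boundary conditions}, Nonlinearity, 11 (1998), pp.~1625--1636.
\bibitem{CDD} M.~Costabel, M.~Dauge, and R.~Duduchava, \emph{Asymptotics without logarithmic terms for crack problems}, Comm. Partial Differential Equations, 28 (2003), pp.~869--926.
\bibitem{Cr} D.~G. Crighton, \emph{The Kutta condition in unsteady flow}, Annu. Rev. Fluid Mech., 17 (1985), pp.~411--445.
\bibitem{DC} C.~R. Doering and P.~Constantin, \emph{Energy dissipation in shear driven turbulence}, Phys. Rev. Lett., 69 (1992), pp.~1648--1651.
\bibitem{Ga} G.~P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations}, 2nd ed., Springer, 2011.
\bibitem{GL} D.~G\'erard-Varet and C.~Lacave, \emph{The two-dimensional Euler equations on singular domains}, Arch. Ration. Mech. Anal., 209 (2013), pp.~131--170.
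\bibitem{GN} E.~Grenier and T.~T. Nguyen, \emph{$L^\infty$ instability of Prandtl layers}, Ann. PDE, 5 (2019).
\bibitem{Ho} E.~Hopf, \emph{Ein allgemeiner Endlichkeitssatz der Hydrodynamik}, Math. Ann., 117 (1941), pp.~764--775.
\bibitem{IP} D.~Iftimie and G.~Planas, \emph{Inviscid limits for the Navier--Stokes equations with Navier friction boundary conditions}, Nonlinearity, 19 (2006), pp.~899--918.
\bibitem{Kad} H.~Kaden, \emph{Aufwicklung einer unstabilen Unstetigkeitsfl\"ache}, Ing.-Arch., 2 (1931), pp.~140--168.
\bibitem{Kato} T.~Kato, \emph{Remarks on zero viscosity limit for nonstationary Navier--Stokes flows with boundary}, in Seminar on Nonlinear Partial Differential Equations, Springer, 1984, pp.~85--98.
\bibitem{La1} C.~Lacave, \emph{Two dimensional incompressible ideal flow around a thin obstacle tending to a curve}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, 26 (2009), pp.~1121--1148.
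\bibitem{La2} C.~Lacave, \emph{Two-dimensional incompressible viscous flow around a thin obstacle tending to a curve}, Proc. Roy. Soc. Edinburgh Sect. A, 139 (2009), pp.~1237--1254.
\bibitem{Ma} Y.~Maekawa, \emph{On the inviscid limit problem of the vorticity equations for viscous incompressible flows in the half-plane}, Comm. Pure Appl. Math., 67 (2014), pp.~1045--1128.
\bibitem{MM} Y.~Maekawa and A.~Mazzucato, \emph{The inviscid limit and boundary layers for Navier--Stokes flows}, in Handbook of Mathematical Analysis in Mechanics of Viscous Fluids, Springer, 2018.
\bibitem{Pu} D.~I. Pullin, \emph{The large-scale structure of unsteady self-similar rolled-up vortex sheets}, J. Fluid Mech., 88 (1978), pp.~401--430.
\bibitem{QE} H.~Quan and G.~L. Eyink, \emph{Onsager theory of turbulence, the Josephson--Anderson relation, and the D'Alembert paradox}, Comm. Math. Phys., 405 (2024).
\bibitem{Ri} J.~R. Rice, \emph{A path independent integral and the approximate analysis of strain concentration by notches and cracks}, J. Appl. Mech., 35 (1968), pp.~379--386.
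\bibitem{Sa} P.~G. Saffman, \emph{Vortex Dynamics}, Cambridge University Press, 1992.
\bibitem{SC} M.~Sammartino and R.~E. Caflisch, \emph{Zero viscosity limit for analytic solutions of the Navier--Stokes equation on a half-space, I and II}, Comm. Math. Phys., 192 (1998), pp.~433--491.
\bibitem{VY} A.~F. Vasseur and J.~Yang, \emph{Boundary vorticity estimates for Navier--Stokes and application to the inviscid limit}, SIAM J. Math. Anal., 55 (2023), pp.~3081--3107.
\end{thebibliography}

\end{document}
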